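\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{The exact rate-distortion function of\\ low density generator matrix codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We determine the limiting distortion of a random check-regular low density generator matrix code, used with an optimal encoder on a binary symmetric source. For every rate and every sufficiently large fixed check degree, it equals the value given by the one-step replica symmetry breaking formula of the cavity method. For these degrees this proves a prediction that dates from 2005. Equivalently, it gives the optimum of random Max-$k$-XORSAT at any fixed clause density above one, for all large $k$. The proof shows that the cavity formula counts locally optimal codewords. It then controls pairs of such codewords by rewiring the graph in a way that keeps both of them locally optimal.

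\section{Introduction}

Low density generator matrix (LDGM) codes are the basic sparse graph codes for lossy compression. Martinian and Wainwright~\cite{MW06} analyzed them by the second moment method, and showed that adding a layer of parity checks lets them approach the Shannon bound with finite degrees. For a plain LDGM code of fixed degree, the same method bounds the distortion from above~\cite{WMM10}, and counting arguments bound it from below, strictly away from the Shannon bound~\cite{DWR08,KU08}. These bounds do not meet. They leave open what distortion the code actually achieves.

Statistical physics proposes an answer. Ciliberti, M\'ezard and Zecchina~\cite{CMZ05,CM05} computed the distortion by the zero temperature cavity method~\cite{MP03} with one step of replica symmetry breaking (1RSB). Aref, Macris and Vuffray~\cite{AMV15} record the exactness of this formula as a conjecture. For even degrees, interpolation shows that the formula is a lower bound on the distortion~\cite{FL03,PT04}. A recent preprint~\cite{OAI26} expresses the free energy for even degrees as an infimum over hierarchies of arbitrary finite depth, which does not say whether one step is enough. The free energy is also known down to the condensation temperature~\cite{CKPZ18}, but the optimal encoder operates below that temperature.

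The closest results that confirm 1RSB predictions on sparse graphs are those of Ding, Sly and Sun on independent sets and on the satisfiability threshold, both for large degrees~\cite{DSS16,DSS22}. There, all constraints are satisfied. In lossy compression a constant fraction of them must be violated. In that regime one step is not always enough: it fails for Max-NAE-SAT at high clause density~\cite{BSZ19}.

This paper proves the 1RSB formula for the LDGM ensemble of~\cite{MW06}, at every rate and for all sufficiently large check degrees, odd or even. We know of no earlier proof that a 1RSB formula gives the optimum of a random Max-CSP of fixed density in its unsatisfiable phase. The argument has two parts. First, we show that the cavity formula is the exponent of the probability that a transmitted word is locally optimal on a binary symmetric channel. For this we adapt van den Berg's disagreement argument~\cite{vdB93}. Second, we bound the second moment by a rewiring argument, related to the colored configuration model of~\cite{BC15}. It reduces the second moment to the square of the first, so no variational problem over pairs has to be solved. The last step combines this with concentration, as in~\cite{Frieze90,MW06}.

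Section~\ref{sec:ensemble} defines the ensemble and the formula. Section~\ref{sec:main} states the theorem and the lemmas behind it. Section~\ref{sec:conclusion} discusses what remains open, and the appendix contains the proofs.

\paragraph{Notation:} Logarithms are natural, $h$ is the binary entropy function, and $|\cdot|$ denotes Hamming weight or cardinality. Binary vectors are added modulo two. The rate $R\in(0,1)$ is fixed. We write $c>0$ for a small constant depending only on $R$, and ``$k$ large'' means larger than a constant depending only on $R$. Terms $o(n)$ refer to $n\to\infty$ with all other parameters fixed. Define $D_0\in(0,\frac12)$ by $h(D_0)=(1-R)\log2$, and put
\[
y_0=\log\frac{1-D_0}{D_0},\qquad p(y)=\frac1{1+e^y},\qquad \bar p=p(y_0/2),\qquad \lambda=\frac{y_0}4,\qquad \vartheta=\frac1{\cosh\lambda}.
\]
Then $D_0<\bar p<\frac12$, and
\begin{equation}\label{eq:chernoff}
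(1-p)e^{-\lambda}+pe^{\lambda}\le\vartheta<1\qquad\text{for all }p\le\bar p .
\end{equation}

\section{The Ensemble and the Cavity Formula}\label{sec:ensemble}

\paragraph{Random LDGM ensemble:} There are $n$ checks and a set $V$ of $m=\lfloor Rn\rfloor$ information bits. Each check has $k$ ordered \emph{slots}, and each slot holds an independent uniformly chosen bit. For $u\in\{0,1\}^V$, entry $a$ of the codeword $Gu$ is the sum of $u$ over the slots of check $a$. For a uniform source word $x\in\{0,1\}^n$, the optimal encoder incurs the total distortion
\[
d(G,x)=\min_u|x+Gu| .
\]
The degree $d_v$ of a bit is the number of slots that hold it. It is asymptotically Poisson with mean $\alpha=k/R$. Two bits are adjacent if they occur in a common check, and this defines distances and connected sets of bits. A slot is \emph{shared with} a set $S\subset V$ if another slot of the same check holds a bit of $S$.

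\paragraph{Poisson tree:} For a node $o$, let $O=\{o\}$ if $o$ is a bit, and let $O$ be its set of bits if $o$ is a check. Let $B_t$ be the set of bits within distance $t$ of $O$. The \emph{ball} of radius $t$ consists of $B_t$ and all checks that meet it. Balls in $G$ converge in law to balls in the \emph{Poisson tree}. In this tree every bit has a Poisson$(\alpha)$ number of child checks, every non-root check has $k-1$ child bits, and a root check has $k$.

\paragraph{Survey propagation:} Fix $y>0$ and a random variable $\pi\in[0,1]$. Draw $d\sim{\rm Poisson}(\alpha)$, and let $\hat\pi_1,\dots,\hat\pi_d$ be independent, each a product of $k-1$ independent copies of $\pi$. Given these, draw $d$ independent \emph{warnings}. The $i$th equals $+1$ or $-1$ with probability $\hat\pi_i/2$ each, and $0$ otherwise. With $N_\pm$ the number of warnings equal to $\pm1$, set
\begin{equation}\label{eq:sp}
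z=\E\big[e^{-y\min(N_+,N_-)}\,\big|\,\hat\pi\big],\qquad
\pi'=1-\frac1z\,\E\big[e^{-yN_+}\ind\{N_+=N_-\}\,\big|\,\hat\pi\big].
\end{equation}
The survey propagation map sends the law of $\pi$ to the law of $\pi'$. The 1RSB functional is
\begin{equation}\label{eq:bethe}
\cB(\pi,y)=R\,\E\log z-(k-1)\,\E\log\Big(1-\frac{1-e^{-y}}2\,\pi^{(1)}\cdots\pi^{(k)}\Big),
\end{equation}
where the $\pi^{(i)}$ are independent copies of $\pi$. Let $\pi_j$ be the $j$th iterate of the map, started from $\pi_0=1$.

\section{Main Results}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $R\in(0,1)$ there is a $k_0$ such that the following holds for each $k\ge k_0$. For every $y\ge y_0/2$, the iterates $\pi_j$ converge in law to a fixed point $\pi_\infty$ of survey propagation. Put $\Phi(y)=\cB(\pi_\infty,y)$ and
\[
D_k(R)=\max_{y\ge y_0/2}\ \frac{-\Phi(y)}{y}.
\]
Then for every $\eta>0$ and all large $n$,
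\[
\Prob\big(|d(G,x)-nD_k(R)|>\eta n\big)\le2e^{-\eta^2n}.
\]
\end{theorem}

The degree $k$ stays fixed as $n\to\infty$, and the formula has no error term in $k$. Since $d(G,x)$ is the least number of violated equations in a random system of $n$ parity equations in $m$ unknowns, the theorem also gives the optimum of random Max-$k$-XORSAT at density $1/R$. The rest of this section sets out the steps of the proof.

\subsection{Locally Optimal Codewords}

We describe a codeword by its residual $e=x+Gu$, and call a check $a$ and its slots \emph{violated} if $e_a=1$. Flipping the bits of $S\subset V$ changes the distortion by
\[
\Delta(S)=|e+G\ind_S|-|e| .
\]
To break ties, give each bit a real label $\xi_v$. Say that $S$ \emph{improves} $(e,\xi)$ if $\Delta(S)<0$, or if $\Delta(S)=0$ and $\sum_{v\in S}\xi_v<0$. Both quantities add over the connected components of $S$, so a minimal improving set is connected.

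When $v\in S$ is flipped after $S\setminus\{v\}$, each slot of $v$ that is neither violated nor shared with $S$ adds $1$ to the distortion, and each other slot subtracts at most $1$. Hence
\begin{equation}\label{eq:half}
\Delta(S)\le\Delta(S\setminus\{v\})\ \Longrightarrow\ \text{at least half the slots of $v$ are violated or shared with $S$.}
\end{equation}
The hypothesis holds for every bit of a minimal improving set.

Under $\Prob_{p,q}$ all coordinates of $(e,\xi)$ are independent. Each $e_a$ is Bernoulli$(p)$, and each $\xi_v$ has an exponential magnitude and an independent sign that is negative with probability $q$. We write $\Prob_p=\Prob_{p,1/2}$. For a family $\cS$ closed under taking subsets, let $L(\cS)$ be the event that no member of $\cS$ improves, and let $\nu_\cS$ be the law conditioned on this event. We write $L(U)$ and $\nu_U$ for the family of all subsets of $U$, and $L_s$ for the family of all sets of size at most $s$.

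Call an event \emph{decreasing} if it is preserved by lowering entries of $e$ and raising entries of $\xi$. Every $L(\cS)$ is decreasing. By Harris's inequality~\cite{Harris60}, decreasing events are positively correlated under a product measure. In particular, conditioning on $L(\cS)$ cannot raise the probability of an increasing event.

\begin{lemma}\label{lem:identity}
For any graph with $n$ checks, any set $U$ of bits, and $p=p(y)$,
\[
\E_x\exp\Big(-y\min_{{\rm supp}\,u\subset U}|x+Gu|\Big)=2^{|U|}\Big(\frac{1+e^{-y}}2\Big)^n\,\Prob_p(L(U)).
\]
If $x$ is weighted by the exponential on the left and ties are broken uniformly, the optimal residual has the law of $e$ under $\nu_U$.
\end{lemma}

Since $L(V)\subset L_s$, Lemma~\ref{lem:identity} turns an upper bound on $\Prob_p(L_s)$ into a lower bound on the distortion. For the other direction we need the stronger event $L_*=L_{\delta m/k}$, where $\delta=\delta(R)$ is a constant small enough for Lemmas~\ref{lem:peierls} and~\ref{lem:expansion}. The next lemma shows that the two events have nearly the same exponent.

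\begin{lemma}\label{lem:peierls}
Let $k$ be large, $p\le\bar p$ and $s\ge1$. For large $n$, each of the following holds with probability at least $0.9$ over $G$:
\[
\Prob_p(L_s)\ge\exp(-40me^{-ck}),\qquad \Prob_p(L_*)\ge\Prob_p(L_s)\exp(-40me^{-cks}).
\]
\end{lemma}

\subsection{Expected Number of Locally Optimal Codewords}

We next show that $\Prob_p(L_s)$ is determined by the local structure of the graph. Fix a node $o$ and two residuals $e,e'$. A finite connected set $T\supset O$ is \emph{weak} if every $v\in T\setminus O$ has the following property for at least one of $e,e'$: at least half the slots of $v$ are violated or shared with $T$. A union of weak sets is weak.

\begin{lemma}\label{lem:weak}
Let $k$ be large. On the Poisson tree, rooted at a bit or a check, let $e,e'$ have independent Bernoulli$(p)$ entries with $p\le\bar p$. For $t\ge1$, the probability that some weak set has $|T\setminus O|\ge t$ is at most $e^{-ckt}$.
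\end{lemma}

Constraints far from $o$ can be felt at $o$ only through a large weak set.

\begin{lemma}\label{lem:swap}
On any graph, let $\cS,\cS'$ contain the same subsets of $B_t$ of size at most $t+k$. Let $\Omega\supset B_t$ be a finite set containing every connected member of $\cS\cup\cS'$ that meets $B_t$. Let $\rho$ be the probability, for independent $e,e'$ with Bernoulli$(p)$ entries, that some weak $T\subset\Omega$ has $|T\setminus O|\ge t$. Then under $\nu_\cS$ and $\nu_{\cS'}$, the probabilities of each of the following differ by at most $\rho$:
\begin{itemize}
\item[(a)] $e_o=1$, when $o$ is a check;
\item[(b)] $\xi_o<0$, when $o$ is a bit;
\item[(c)] some member of the family contains $o$ and has $\Delta=0$, when $o$ is a bit.
\end{itemize}
\end{lemma}

Integrating these local probabilities gives the exponent of $L_s$ and identifies it with the cavity formula.

\begin{proposition}\label{prop:local}
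Let $k$ be large. There are a continuously differentiable function $\Psi$ on $(0,\bar p]$, with $-40e^{-ck}\le\Psi\le0$, and numbers $\epsilon_s\to0$, such that:
\begin{itemize}
\item[(a)] Let $s>k$, and let $G_n$ be any sequence of graphs in which the empirical laws of the balls of radius $2s$, about bits and about checks, converge to those of the Poisson tree. Then
\[
\limsup_n\big|n^{-1}\log\Prob_p(L_s)-\Psi(p)\big|\le\epsilon_s .
\]
\item[(b)] For $y\ge y_0/2$ the iterates $\pi_j$ converge in law to a fixed point, and
\begin{equation}\label{eq:phipsi}
\Phi(y)=(R-1)\log2+\log(1+e^{-y})+\Psi(p(y)).
\end{equation}
\end{itemize}
\end{proposition}

\subsection{Dependence Between Locally Optimal Codewords}

It remains to show that locally optimal codewords are not concentrated on a few source words. Two residuals $e,e'$ belong to the same source word when $Gu=e+e'$ has a solution. We want to show that, on average, this system has about $2^{m-n}$ solutions, as it would for a random right-hand side. The difficulty is that local optimality ties $e$ and $e'$ to the graph. We will see that it does so only through a small set of bits, and that the slots holding the other bits can be rewired.

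We need some expansion properties. Put $\gamma=(\frac12-\bar p)/3$.

\begin{lemma}\label{lem:expansion}
There are $\delta,\kappa>0$ depending only on $R$ such that, with $\beta=\delta R/20$ and $\chi=\frac12\min\{1,\kappa\log(1/\vartheta)\}$, the following hold with probability $1-o(1)$ when $k$ is large.
\begin{itemize}
\item[(i)] If $|S|\le\delta m/k$, at most $\gamma k|S|/8$ slots of bits of $S$ are shared with $S$.
\item[(ii)] Any $b\le\delta m/k$ checks contain at least $7kb/8$ distinct bits.
\item[(iii)] If $|U|\ge\chi m$, all but $\beta n/4$ checks contain at least $\chi k/2$ distinct bits of $U$.
\item[(iv)] $|Gu|\ge\kappa n$ unless $u$ is \emph{near}, meaning that $|u|\le\delta m/(2k)$, or that $k$ is even and $m-|u|\le\delta m/(2k)$.
\end{itemize}
\end{lemma}

\paragraph{Fragile bits:} A bit $v$ is a \emph{seed} for $e$ if $d_v\notin[\alpha/2,2\alpha]$, or if more than $(\frac12-2\gamma)d_v$ of its slots are violated. Call $e$ \emph{tame} if it has at most $m/k^3$ seeds. For tame $e$, build $F(e)$ by starting from the seeds and repeatedly adding any bit $v$ with more than $\gamma d_v$ slots shared with the current set. For other $e$, put $F(e)=\emptyset$. Property (i) implies
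\begin{equation}\label{eq:Fsmall}
|F(e)|\le3m/k^3 .
\end{equation}
Indeed, otherwise consider the first $2\lceil m/k^3\rceil$ bits of the construction. At least half of them are not seeds, and each of those has more than $\gamma k/2$ slots shared with that set.

Fix $s>k$. With probabilities taken over symmetric labels $\xi$, define
\[
W(e)=\Prob(L_*\mid e),\qquad \overline W(e)=\Prob\big(\text{no subset of $F(e)$ of size at most $s$ improves}\mid e\big).
\]
Then $W\le\overline W$ for large $n$.

\paragraph{Colors:} At level $0$ all bits have the same color. The color of $v$ at level $i+1$ is the multiset, over the slots holding $v$, of pairs consisting of the position of the slot and the tuple of level-$i$ colors in its check. We use level $r=10s$. The color of a bit then records its computation tree to depth $r$, and in particular its degree. The color of a check is the tuple of colors of its bits.

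Let $\cK$ be the set of graphs whose empirical laws of bit colors and check colors are within total variation $o(1)$ of those of the Poisson tree. The tolerance tends to zero slowly enough that $\Prob(\cK)\to1$. Let $\cK'$ consist of the graphs in $\cK$ with at most $n/\sqrt{\log n}$ node-disjoint cycles through at most $r$ checks each. A graph is \emph{good} if it lies in $\cK'$ and satisfies (i)--(iv).

\begin{lemma}\label{lem:envelope}
Let $k$ be large and $p\le\bar p$. Then $\Prob(\cK\setminus\cK')=e^{-\omega(n)}$. Every sequence of graphs in $\cK'$ satisfies the hypothesis of Proposition~\ref{prop:local}(a), and uniformly on $\cK'$,
\[
\Prob_p(e\text{ is not tame})\le e^{-m/(2k^4)},\qquad \E_p\overline W(e)\le e^{n(\Psi(p)+\epsilon_s)+o(n)} .
\]
\end{lemma}

The following proposition is the main step. Here $\Prob_p(e)=p^{|e|}(1-p)^{n-|e|}$.

\begin{proposition}\label{prop:pairs}
Let $k$ be large and $p\le\bar p$. For large $n$, each good graph has a set $\cE(G)\subset\{0,1\}^V$ of size at most $e^{\chi n}$ such that
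\[
\Gamma(G)=\sum_{e\ \rm tame}\ \sum_{u\notin\cE(G)}\Prob_p(e)W(e)\,\Prob_p(e+Gu)W(e+Gu)
\]
satisfies $\E\big[\Gamma(G)\ind\{G\text{ good}\}\big]\le2^{m-n}e^{2n(\Psi(p)+\epsilon_s)+o(n)}$.
\end{proposition}

The competitors $u$ of a locally optimal codeword therefore fall into three groups. Near ones are excluded by local optimality. The other members of $\cE(G)$ are few enough for a union bound. The rest are counted to the exact exponent by Proposition~\ref{prop:pairs}.

\section{Concluding Remarks}\label{sec:conclusion}

For large check degree, the distortion of a random LDGM code is given exactly by survey propagation. The lower bound uses only the local structure of the graph, so no sequence of codes with the Poisson tree as its local limit does better than the random ensemble.

We have not estimated $k_0$, and the theorem makes no claim about the degrees $3$ to $6$ for which the formula is tabulated in~\cite{AMV15}. Deciding for exactly which pairs $(k,R)$ one step of symmetry breaking suffices remains open. The theorem concerns the optimal encoder and does not provide an efficient one.

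\appendix

\section{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:identity}:]
Given $x$ and symmetric labels $\xi$, almost surely exactly one $u$ supported in $U$ minimizes $(|x+Gu|,\sum_v\xi_vu_v)$ in lexicographic order. By symmetry it is uniform among the minimizers of $|x+Gu|$. A given $u$ is this minimizer if and only if $L(U)$ holds for the residual $x+Gu$ and the labels $(-1)^{u_v}\xi_v$. These labels have the same law as $\xi$. Summing over $u$ and substituting $e=x+Gu$, the left side becomes
\[
2^{|U|-n}\sum_ee^{-y|e|}\,\Prob(L(U)\mid e).
\]
Since $e^{-y|e|}=(1+e^{-y})^n\Prob_p(e)$, both claims follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peierls}:]
Put $\zeta=(1-\vartheta)/4$ and require $\delta\le\zeta$. Fix $S$ of size $t\le\delta m/k$, and let $\mu=kt/m$. Let $j_a$ be the number of slots of check $a$ that hold bits of $S$. Then $\Prob(j_a=1)\ge\mu/2$ and $\Prob(j_a=j)\le\mu^j/j!$. If $S$ is connected and improves, then $\sum_a(j_a-1)_+\ge t-1$ and $\Delta(S)\le0$. The checks are independent, so by~\eqref{eq:chernoff} the probability of this, over $G$ and $e$, is at most
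\[
(\mu/\zeta)^{t-1}\Big(1-(1-\vartheta)\frac\mu2+\sum_{j\ge2}\frac{\mu^j}{j!}(\zeta/\mu)^{j-1}\Big)^n\le(\mu/\zeta)^{t-1}e^{-\zeta kt}.
\]
There are at most $(ek/\mu)^t$ sets of size $t$. For large $k$, the expected number of connected improving sets of size $t$ is therefore at most $me^{-ckt}$.

Given $G$, let $P_S$ be the probability that $S$ improves. It is at most $\frac12$, by symmetry at $p=\frac12$ and monotonicity in $p$. Harris's inequality and $1-P_S\ge e^{-2P_S}$ give
\[
\Prob_p(L_s)\ge\exp\Big(-2\sum_{|S|\le s}P_S\Big),\qquad
\Prob_p(L_*)\ge\Prob_p(L_s)\exp\Big(-2\sum_{s<|S|\le\delta m/k}P_S\Big),
\]
where the sums run over connected sets. Their expectations are at most $2me^{-ck}$ and $2me^{-cks}$. Apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weak}:]
A connected set $T\supset O$ contains the parent bit of each $v\in T\setminus O$. If $b_v$ child checks of $v$ contain further bits of $T$, then $v$ has $1+b_v$ shared slots. If $T$ is weak, then for each such $v$
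\[
e^{\lambda(1+b_v)}\Big(\prod_ae^{-\lambda(1-2e_a)}+\prod_ae^{-\lambda(1-2e'_a)}\Big)\ge1,
\]
where $a$ runs over the other child checks of $v$. These factors are independent for different $v$. By~\eqref{eq:chernoff}, the mean of each is at most $2e^{\lambda(1+b_v)}$ times one factor $\vartheta$ for each such $a$.

Put $A=e^{\alpha(1-\vartheta)/2}$, and give each bit the weight $A$ times this bound. Let $X_j$ be the expected sum, over subtrees of depth less than $j$ rooted at a given non-root bit, of the product of the weights. Then $X_0=0$, and the Poisson generating function gives
\[
X_{j+1}\le2Ae^\lambda\exp\Big(\alpha\big[\vartheta-1+e^\lambda((1+X_j)^{k-1}-1)\big]\Big).
\]
Since $Ae^{\alpha(\vartheta-1)}=1/A$ is exponentially small in $k$, induction gives $X_j\le4e^\lambda/A$ for large $k$. Consequently
\[
\E\sum_{T\ne O\ \rm weak}A^{|T\setminus O|}\le\exp\big(k\alpha[(1+4e^\lambda/A)^{k-1}-1]\big)-1\le1,
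\]
and the probability in question is at most $A^{-t}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:swap}:]
Draw $(e,\xi)\sim\nu_\cS$ and $(e',\xi')\sim\nu_{\cS'}$ independently. Let $T$ be the union of all weak subsets of $\Omega$. The event $|T\setminus O|\ge t$ is increasing, so it has probability at most $\rho$. Outside this event, $T\subset B_{t-1}$ and $|T|\le t+k$. In that case exchange the two configurations on the bits of $T$ and on all checks that meet $T$.

\emph{The exchange does not alter $T$.} Consider any connected $T'\supset T$. For a bit of $T$, the two residuals are exchanged on all its checks. For a bit of $T'\setminus T$, the only exchanged checks are those where its slot is shared with $T'$. So $T'$ is weak after the exchange if and only if it was weak before. Since $T$ is the largest weak set, it is unchanged. The exchange is thus an involution that preserves the unconditioned product measure.

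\emph{The exchange preserves $L(\cS)\times L(\cS')$.} Suppose a member of $\cS$ improves the first configuration after the exchange, and take a minimal one, $S$. If $S$ neither meets nor is adjacent to $T$, it improved that configuration before the exchange, which is impossible. Otherwise $S\subset\Omega$, and $S\cup T$ is weak by~\eqref{eq:half}. So $S\subset T$. Then $S$ belongs to $\cS'$ and improved the second configuration before the exchange, which is also impossible. The same argument applies to the second configuration.

The exchange therefore preserves $\nu_\cS\otimes\nu_{\cS'}$ on the event $|T\setminus O|<t$. It swaps the occurrences of (a) and of (b) between the two configurations. For (c), suppose that $S\ni o$ is in the family and has $\Delta(S)=0$. All members have $\Delta\ge0$, so we may replace $S$ by its component containing $o$. Then $S$ is weak by~\eqref{eq:half}, so $S\subset T$. Hence (c) is swapped as well.
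\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}:]
Move the parameters $(p,q)$ from $(0,0)$ to $(0,\frac12)$, and then to $(p,\frac12)$. At $(0,0)$ no set improves. Write $\tau$ for the moving parameter. Its \emph{sites} are the bits on the first leg and the checks on the second. For a site $o$, let $A_o$ be the event (b) or (a) of Lemma~\ref{lem:swap}, respectively. Then
\begin{equation}\label{eq:deriv}
\frac{\partial}{\partial\tau}\log\Prob(L(\cS))=\sum_of_\cS(o),\qquad f_\cS(o)=\frac{\nu_\cS(A_o)-\tau}{\tau(1-\tau)} .
\end{equation}
By Harris's inequality $f_\cS(o)\in[-2,0]$. Under the hypotheses of Lemma~\ref{lem:swap},
\begin{equation}\label{eq:fdiff}
|f_\cS(o)-f_{\cS'}(o)|\le\min\{2,2\rho/\tau\}\le2\sqrt{\rho/\tau}.
\end{equation}
On the Poisson tree rooted at $o$, Lemma~\ref{lem:weak} and~\eqref{eq:fdiff} show that $\E f_{B_t}(o)$ converges to a limit $g(\tau)$, with error at most $2(e^{-ckt}/\tau)^{1/2}$. So $g$ is bounded, and continuous for $\tau>0$. Writing $g_1,g_2$ for the limits on the two legs, define
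\[
\Psi(p)=R\int_0^{1/2}g_1(\tau)\,d\tau+\int_0^pg_2(\tau)\,d\tau .
\]
This function is nonpositive and continuously differentiable.

\emph{Part (a).} Put $t=s-k$. At each site of $G_n$, compare the family of sets of size at most $s$ with the family of subsets of $B_t$, taking $\Omega=B_{2s}$. Both $f_{B_t}(o)$ and $\rho$ are bounded functions of the ball of radius $2s$, so their averages over sites converge to their expectations on the tree. By~\eqref{eq:fdiff}, the average of $f$ for the first family is within $4(e^{-ckt}/\tau)^{1/2}+o(1)$ of $g(\tau)$. Integrating~\eqref{eq:deriv} with dominated convergence proves (a), with $\epsilon_s=O(e^{-ck(s-k)/2})$. The bound $\Psi\ge-40e^{-ck}$ follows from Lemma~\ref{lem:peierls} by letting $s\to\infty$.

\emph{Part (b): the recursion on finite trees.} Let $\cT_0$ be a single bit fixed to zero. Let $\cT_{j+1}$ be a free bit with a Poisson$(\alpha)$ number of checks, each joined to $k-1$ independent copies of $\cT_j$. Let $\cC_j$ be a check joined to $k$ independent copies of $\cT_j$. For any such tree, let $Z$ be the left side of Lemma~\ref{lem:identity}, with $U$ the set of free bits.

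Weight the source word as in that lemma. Call the root of $\cT_j$ \emph{decided} if it takes the same value in all optimal assignments, and let $\pi_j$ be the weighted probability of this, given the tree. In particular $\pi_0=1$.

Consider a child check of the root. If one of its $k-1$ branches is undecided, the check can be satisfied at no cost for either value of the root. If all are decided, one value of the root costs $0$ and the other costs $1$, and the preferred value is uniform because the source bit is. So the check sends a warning with the law described in Section~\ref{sec:ensemble}. The root pays $\min(N_+,N_-)$, and is undecided exactly when $N_+=N_-$. Thus $\pi_j$ obeys~\eqref{eq:sp}, and $Z(\cT_{j+1})$ is $z$ times the product of $Z$ over the branches. Likewise, $Z(\cC_j)$ is the product of $Z$ over its branches times the argument of the last logarithm in~\eqref{eq:bethe}.

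By Lemma~\ref{lem:identity}, $1-\pi_j$ is the probability of event (c) of Lemma~\ref{lem:swap} under $\nu_{B_{j-1}}$. Hence $\pi_j$ converges in $L^1$ on the Poisson tree. By continuity of~\eqref{eq:sp} the limit is a fixed point. Since $|\log z|\le yd$, we also have $\cB(\pi_j,y)\to\Phi(y)$.

Because $R\alpha(k-1)=k(k-1)$, the contributions of the branches cancel in expectation, and
\[
\cB(\pi_j,y)=R\,\E\log Z(\cT_{j+1})-(k-1)\,\E\log Z(\cC_j).
\]
The same combination of the numbers of free bits equals $R$, and of the numbers of checks equals $1$. For a bit $v$, let $U(v)$ be the set of bits within distance $j$ of $v$. For a check $a$, let $U(a)$ be the set of bits within distance $j-1$ of a bit of $a$. Lemma~\ref{lem:identity} now gives
\begin{gather*}
\cB(\pi_j,y)=(R-1)\log2+\log(1+e^{-y})+\Psi_j,\\
\Psi_j=R\,\E\log\Prob_p\big(L(U(v))\big)-(k-1)\,\E\log\Prob_p\big(L(U(a))\big),
\end{gather*}
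where $v$ and $a$ are the roots of Poisson trees. It remains to show that $\Psi_j\to\Psi(p)$.

\emph{Part (b): telescoping.} Differentiate $\Psi_j$ along the two legs using~\eqref{eq:deriv}. The Poisson tree is a local limit of finite graphs, so it obeys the mass transport principle~\cite{AL07}: if bit roots have weight $R$ and check roots have weight $1$, the expected sum of an invariant function of the root and a second node is unchanged when the two nodes trade roles. Moving the root to the site $o$, the derivative equals
\[
\E\Big[\sum_vf_{U(v)}(o)-(k-1)\sum_af_{U(a)}(o)\Big]
\]
on the second leg, and $R$ times this on the first. Let $a(v)$ be the parent check of $v$. Every check has $k-1$ children, except that a root check has $k$. So the expression in brackets is
\[
f_{U(o)}(o)+\sum_{v\ne o}\big[f_{U(v)}(o)-f_{U(a(v))}(o)\big].
\]
The expectation of the first term tends to $g(\tau)$. In the sum, only bits $v\in B_{j+1}$ contribute. The sets $U(v)$ and $U(a(v))$ differ only in descendants of $v$ at distance $j$ from $v$, so they agree on $B_{j-1}$. By~\eqref{eq:fdiff}, Lemma~\ref{lem:weak} and Cauchy--Schwarz, the expected absolute value of the sum is at most
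\[
2\big(\E|B_{j+1}|^2\big)^{1/2}\big(e^{-ck(j-1)}/\tau\big)^{1/2}.
\]
The first factor is at most $(Ck^2)^{j+2}$ for a constant $C=C(R)$. For large $k$, the integral of this bound over $\tau$ tends to zero as $j\to\infty$. Hence $\Psi_j\to\Psi(p)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expansion}:]
For (i), let $\mu=k|S|/m\le\delta$, and define $j_a$ as in the proof of Lemma~\ref{lem:peierls}. Then $\E\,\mu^{-j_a\ind\{j_a\ge2\}/2}\le1+\mu$. So $S$ fails with probability at most $e^{n\mu}\mu^{\gamma k|S|/16}$, which is at most $\mu^{\gamma k|S|/32}$ when $\delta$ is small.

For (ii), let $\mu=kb/m$ and reveal the $kb$ slots in turn. Each repeats an earlier bit with conditional probability at most $\mu$. So the set fails with probability at most $2^{kb}\mu^{kb/8}$, which is at most $\mu^{kb/16}$ when $\delta\le2^{-16}$. In both cases there are at most $(Ck/\mu)^t$ sets of size $t$, and the union bound is $o(1)$ for large $k$.

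For (iv), a check is odd on $u$ with probability $\frac12(1-(1-2w)^k)$, where $w=|u|/m$. If $u$ is not near, this is at least $\kappa_1=\frac12(1-e^{-\delta})$, and so $\Prob(|Gu|\le\kappa_1n/2)\le e^{-\kappa_1n/8}$. Choose $w_1$ with $h(w_1)<\kappa_1/16$. A union bound handles all $u$ with $w\notin[w_1,1-w_1]$. For the remaining $u$, the probability of an odd check tends to $\frac12$ uniformly as $k\to\infty$. A union bound over $2^m$ words handles these if $\kappa\le\kappa_1/2$ and $h(\kappa)+\kappa\log2<(1-R)\log2$.

For (iii), a given check fails for a given $U$ with probability at most $e^{-\chi k/8}+o(1)$. The union bound $2^{m+n}(e^{-\chi k/8}+o(1))^{\beta n/4}$ is $o(1)$ for large $k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:envelope}:]
Call a cycle short if it passes through at most $r$ checks. The expected number of families of $j$ node-disjoint short cycles is at most $C^j/j!$, with $C=C(R,k,s)$. Taking $j=\lceil n/\sqrt{\log n}\rceil$ gives the first claim.

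In a graph of $\cK'$, some set of $o(n)$ nodes meets all short cycles. A node whose ball of radius $3s$ is not a tree lies within distance $3s+2$ of this set. For any $K$, each node of the set is that close to at most $K$ nodes whose depth-$r$ computation trees have size at most $K$. The fraction of nodes with larger computation trees tends to zero as $K\to\infty$, because the colors converge. So all but $o(n)$ balls of radius $3s$ are trees. Such balls are determined by the colors, and the hypothesis of Proposition~\ref{prop:local}(a) follows.

At most $me^{-ck}$ bits have degree outside $[\alpha/2,2\alpha]$ or occur twice in a check. For any other bit, the indicator $X_v$ of being a seed has mean at most $e^{-\gamma^2k}$, by Hoeffding's inequality. Each $e_a$ affects at most $k$ of the $X_v$, so the generalized H\"older inequality~\cite{Finner92} gives
\[
\E\,e^{\sum_vX_v/k}\le\prod_v\big(\E\,e^{X_v}\big)^{1/k}\le\exp\big(2me^{-\gamma^2k}/k\big).
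\]
Markov's inequality yields the bound on the probability that $e$ is not tame.

Let $Y$ be the union of all connected sets of at most $s$ bits whose slots contain a cycle. There are $o(n)$ bits in $Y$ and $o(n)$ checks meeting $Y$. Suppose that $e$ is tame and that no subset of $F(e)$ of size at most $s$ improves $(e,\xi)$. Set $e$ to zero on the checks meeting $Y$, and replace $\xi$ by $|\xi|$ on $Y$. We claim that the new configuration lies in $L_s$.

If not, take a minimal improving set $S$ of size at most $s$. It is not contained in $Y$, so its slots form a forest. It also improves the original configuration, so $S\setminus F(e)$ is nonempty. Some $v\in S\setminus F(e)$ then has at most one slot shared with $S\setminus F(e)$. The number of its slots that are violated or shared with $S$ is at most $(\frac12-2\gamma)d_v+\gamma d_v+1<d_v/2$. This contradicts~\eqref{eq:half}.

The new configuration has the law $\Prob_p$ conditioned on an event of probability $e^{-o(n)}$. Hence
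\[
\E_p\overline W\le e^{o(n)}\,\Prob_p(L_s)+e^{-m/(2k^4)}.
\]
Apply Proposition~\ref{prop:local}(a), and note that $\Psi\ge-40e^{-ck}>-R/(2k^4)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}:]
\emph{Step 1: rewiring.} Consider triples $(G,e,e')$ with $G\in\cK$ and $e$ tame, and put $F=F(e)\cup F(e')$. A slot is \emph{free} if its bit is outside $F$. The \emph{type} of a check $a$ consists of its color, the values $e_a,e'_a$, and the sets of positions that hold bits of $F(e)$ and of $F(e')$. Let $n_\tau$ be the number of checks of type $\tau$. Since the colors converge, there are $o(n)$ types, and by concavity
\begin{equation}\label{eq:types}
\sum_\tau\log(n_\tau+1)=o(n)
\end{equation}
uniformly over triples.

A \emph{rewiring} permutes, for each type $\tau$ and each free position $i$, the bits in position $i$ among the checks of type $\tau$. Every bit keeps its number of slots of each type and position. By induction on the level, all colors are preserved. The seeds of $e$ and $e'$ are preserved, and so is tameness.

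The set $F(e)$ is also preserved. The slots holding its bits are untouched, so its bits can be added in the same order as before. Every other bit keeps its number of slots shared with $F(e)$, so it is never added. The same holds for $F(e')$. It follows that the types and the numbers $\overline W(e),\overline W(e')$ are preserved.

The triples thus split into orbits, which we call \emph{classes}. All graphs are equally likely in the ensemble, and independent uniform permutations produce a uniform member of a class.

Call a check \emph{heavy} if at least $k/2$ of its slots hold bits of $F$, and \emph{light} otherwise. For a word $u$, let $\sigma_{\tau,i}$ be the average of $(-1)^{u_v}$ over the bits $v$ in free position $i$ of the checks of type $\tau$. The \emph{profile} $(\sigma_{\tau,i})$ depends only on the class and on $u$ outside $F$. Put $\Pi_\tau=\prod_i|\sigma_{\tau,i}|$, the product being over free positions.

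A light check of type $\tau$ is \emph{biased} if $\Pi_\tau>(R/16)^2$. Let $b$ be the number of biased checks, and call $u$ \emph{regular} if $b\le\beta n$. A free slot of a biased check is \emph{wrong} if $(-1)^{u_v}$ differs from the sign of $\sigma_{\tau,i}$. In every graph of the class, the average number of wrong slots over the checks of a biased type is
\[
\tfrac12\sum_i(1-|\sigma_{\tau,i}|)\le-\tfrac12\log\Pi_\tau\le\log(16/R).
\]
So, with $C=2\log(16/R)$,
\begin{equation}\label{eq:wrong}
\text{at least half the biased checks have at most $C$ wrong slots.}
\end{equation}

\emph{Step 2: irregular words are few.} For good $G$, let $\cE(G)$ be the set of words $u$ that are not regular for some pair $(e,e')$ with $e$ tame. We count them by describing them.

First give $F(e)$, $F(e')$ and $u$ on $F$. By~\eqref{eq:Fsmall} this takes $O(m\log k/k^3)$ bits. Next give the signs of the $\sigma_{\tau,i}$ for all types whose color occurs in $G$, which takes $o(n)$ bits.

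By~\eqref{eq:wrong}, more than $\beta n/2$ biased checks have at most $C$ wrong slots. While at least $\chi m$ values of $u$ are undetermined, property (iii) provides such a check with at least $\chi k/2$ undetermined bits. Giving its values $e_a,e'_a$ and its wrong slots determines $u$ on all of its bits. At most $2m/(\chi k)$ checks are used. Giving the set of these checks and their data takes $O(n\log k/k)$ bits, with a constant depending only on $R$. Finally give the fewer than $\chi m$ remaining values. For large $k$ this shows $|\cE(G)|\le e^{\chi n}$.

\emph{Step 3: the probability of being a solution.} Fix a class that contains a good graph. We will show that, averaged over the class,
\begin{equation}\label{eq:class}
\#\{u\text{ regular}:Gu=e+e'\}\le2^{m-n}e^{o(n)} .
\end{equation}

The equations of the heavy checks, restricted to the unknowns in $F$, have the same matrix throughout the class. We claim that its rows are linearly independent, and verify this in the good graph. By~\eqref{eq:Fsmall} and (i), the number $H$ of heavy checks is at most $|F|\le\delta m/k$. By (ii), any $j\ge1$ of them have at least $3kj/4$ slots whose bit occurs only once among those $j$ checks. At most $kj/2$ of their slots are free, so one of these bits lies in $F$. This proves the claim. Thus, for every rewiring and every choice of $u$ outside $F$, exactly $2^{|F|-H}$ choices of $u$ on $F$ satisfy the heavy checks.

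The light checks are rewired independently of the heavy ones. For fixed $u$, the signs in position $i$ of type $\tau$ are distributed as independent signs of mean $\sigma_{\tau,i}$, conditioned on their average being $\sigma_{\tau,i}$. This conditioning event has probability at least $1/(n_\tau+1)$. With independent signs, a check has a prescribed parity with probability at most $(1+\Pi_\tau)/2$. By~\eqref{eq:types}, the average in~\eqref{eq:class} is therefore at most
\begin{equation}\label{eq:sumu}
2^{|F|-n}e^{o(n)}\sum_{u|_{V\setminus F}\ \rm regular}\exp\Big(\sum_{\tau\ \rm light}n_\tau\Pi_\tau\Big).
\end{equation}

\emph{Step 4: entropy pays for the bias.} By~\eqref{eq:types} there are $e^{o(n)}$ profiles. Fix a regular one, and let $P$ be the fraction of words on $V\setminus F$ that have it. Let $d_{\tau,i}\le2\alpha$ be the common degree of the bits in free position $i$ of type $\tau$, and put
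\[
Q=\sum_{\tau,i}n_\tau\sigma_{\tau,i}^2/d_{\tau,i}.
\]
For $v\notin F$, let $w_v$ be the average of $\sigma_{\tau,i}$ over the slots of $v$. Then $\sum_vw_v^2\le Q$, and every word with this profile has $\sum_vw_v(-1)^{u_v}=Q$. Hoeffding's inequality gives
\begin{equation}\label{eq:P1}
P\le e^{-Q/2}.
\end{equation}

We also claim that
\begin{equation}\label{eq:P2}
P\le e^{-2b}.
\end{equation}
Assume $b\ge1$, work in the good graph, and put $b'=\min\{\lceil b/2\rceil,\lfloor\delta m/k\rfloor\}$. By~\eqref{eq:wrong}, each word with this profile has $b'$ biased checks with at most $C$ wrong slots each. For large $k$ there are at most $\binom b{b'}\le k^{2b'}$ ways to choose these checks, and at most $(k+1)^{Cb'}$ ways to choose their wrong slots. By (ii), these choices determine $u$ on at least $7kb'/8-kb'/2=3kb'/8$ bits outside $F$. Hence $P\le e^{-kb'/5}$ for large $k$. Since $b\le\beta n=\delta Rn/20$, we have $kb'/5\ge2b$, which proves~\eqref{eq:P2}.

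Now consider a light type that is not biased. It has $j>k/2$ free positions. For $k\ge8$, the inequality of arithmetic and geometric means gives
\[
\sum_i\frac{\sigma_{\tau,i}^2}{d_{\tau,i}}\ge\frac{j}{2\alpha}\,\Pi_\tau^{2/j}\ge\frac R4\,\Pi_\tau^{1/2}\ge4\,\Pi_\tau .
\]
A biased check has $\Pi_\tau\le1$. So the exponent in~\eqref{eq:sumu} is at most $Q/4+b$. The geometric mean of~\eqref{eq:P1} and~\eqref{eq:P2} gives $P\le e^{-Q/4-b}$. Each profile therefore contributes at most $2^{m-|F|}$ to the sum in~\eqref{eq:sumu}, and~\eqref{eq:class} follows.

\emph{Step 5: summing over classes.} A word outside $\cE(G)$ is regular for every pair. Bound $W$ by $\overline W$, which is constant on classes, and apply~\eqref{eq:class} to each class that contains a good graph. This gives
\[
\E\big[\Gamma(G)\ind\{G\text{ good}\}\big]\le2^{m-n}e^{o(n)}\,\E\big[(\E_p\overline W)^2\,\ind\{G\in\cK\}\big].
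\]
Lemma~\ref{lem:envelope} bounds the contribution of $\cK'$. Since $\overline W\le1$, the contribution of $\cK\setminus\cK'$ is $e^{-\omega(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}:]
The convergence of $\pi_j$ is Proposition~\ref{prop:local}(b). Resampling one check and its source bit changes $d(G,x)$ by at most $1$. By McDiarmid's inequality~\cite{McD89}, a deviation of $tn$ from the mean in a given direction has probability at most $e^{-2t^2n}$. It therefore suffices to show that $\E\,d(G,x)/n\to D_k(R)$.

\emph{Lower bound.} Let $y\ge y_0/2$ and $G\in\cK'$. By Jensen's inequality, Lemma~\ref{lem:identity}, the inclusion $L(V)\subset L_s$ and Proposition~\ref{prop:local},
\[
-y\,\E_xd(G,x)\le\log\E_xe^{-yd(G,x)}\le n(\Phi(y)+\epsilon_s)+o(n).
\]
Since $\Prob(\cK')\to1$ and $s$ is arbitrary, $\liminf\E\,d(G,x)/n\ge-\Phi(y)/y$.

\emph{Choice of $y$.} Without the term $\Psi$ in~\eqref{eq:phipsi}, the function $-\Phi(y)/y$ would have its unique maximum $D_0$ at $y_0$ and would tend to $0$ at infinity. Since $|\Psi|\le40e^{-ck}$, for large $k$ the maximum defining $D=D_k(R)$ is attained at some $y>y_0/2$. Fix this $y$, and write $p=p(y)$ and $\Psi=\Psi(p)$. Then
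\[
\Phi(y)=-yD,\qquad\Phi'(y)=-D .
\]
Fix $0<\eta<\chi/(2\lambda)$, and let $\cW$ be the set of $e$ with $\big||e|-Dn\big|\le\eta n$. The first identity and~\eqref{eq:phipsi} give
\begin{equation}\label{eq:typical}
\big|\log\Prob_p(e)-(m-n)\log2-n\Psi\big|\le y\eta n+1\qquad\text{for }e\in\cW .
\end{equation}

Take $s$ large, and put $\epsilon=\epsilon_s+40e^{-cks}$. By Lemmas~\ref{lem:peierls}, \ref{lem:expansion} and~\ref{lem:envelope}, Propositions~\ref{prop:local} and~\ref{prop:pairs}, and Markov's inequality, with probability at least $\frac12$ the graph is good and satisfies
\begin{equation}\label{eq:goodG}
\Prob_p(L_*)\ge e^{n(\Psi-\epsilon)-o(n)},\qquad\Gamma(G)\le2^{m-n}e^{2n(\Psi+\epsilon)+o(n)} .
\end{equation}
Fix such a graph, and let $\nu$ be $\Prob_p$ conditioned on $L_*$.

\emph{Typical residuals.} By Lemma~\ref{lem:envelope} and~\eqref{eq:goodG}, $e$ is tame with $\nu$-probability $1-o(1)$ once $s$ is large. Since $\Phi'(y)=-D$, there is a $t>0$, independent of $s$, such that
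\[
\Phi(y\mp t)-\Phi(y)\mp tD-t\eta\le-t\eta/2 .
\]
An exponential Markov bound, with Proposition~\ref{prop:local}(a) applied at $y\mp t$, gives
\[
\Prob_p(L_s,\ e\notin\cW)\le e^{n(\Psi+\epsilon-t\eta/2)+o(n)} .
\]
So $\nu(\cW)=1-o(1)$ once $s$ is large.

\emph{Multiplicity.} Define
\[
K(x)=\sum_uW(x+Gu)\,\ind\{x+Gu\in\cW\}.
\]
This function is constant on cosets of the code. We bound $K(e)$ for $e\sim\nu$ by splitting the sum into three parts.

The near words contribute at most $2$. Indeed, fix $\xi$ and consider two distinct words of weight at most $\delta m/(2k)$. They differ in at most $\delta m/k$ bits, so almost surely one of them is lexicographically better than the other, in the sense of the proof of Lemma~\ref{lem:identity}. Hence at most one such $u$ has $\big(e+Gu,((-1)^{u_v}\xi_v)_v\big)\in L_*$. Averaging over $\xi$ bounds their total contribution by $1$. For even $k$, their complements give the same codewords and contribute the same amount.

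If $e\in\cW$, a word of $\cE(G)$ that is not near can contribute only if $|e+Gu|-|e|\le2\eta n$. The existence of such a word is an increasing event. By Harris's inequality, property (iv) and~\eqref{eq:chernoff}, its $\nu$-probability is at most
\[
e^{\chi n}\,e^{2\lambda\eta n}\,\vartheta^{\kappa n}\le e^{-(\chi-2\lambda\eta)n}=o(1).
\]

By~\eqref{eq:typical} and~\eqref{eq:goodG}, the expected contribution of the words outside $\cE(G)$, on the event that $e$ is tame, is at most
\[
\frac{\Gamma(G)}{\Prob_p(L_*)\,\min_{e'\in\cW}\Prob_p(e')}\le e^{n(3\epsilon+y\eta)+o(n)} .
\]
So with $\nu$-probability at least $\frac12$ we have both $e\in\cW$ and $K(e)\le e^{n(3\epsilon+y\eta)+o(n)}$.

\emph{Upper bound.} If $K(x)>0$, then $d(G,x)\le(D+\eta)n$. Dividing the definition of $K(x)$ by $K(x)$ and averaging over $x$ gives
\[
\Prob_x(K(x)>0)=2^{m-n}\sum_{e\in\cW:\,W(e)>0}\frac{W(e)}{K(e)}
\ge e^{-n\Psi-y\eta n-1}\,\Prob_p(L_*)\,\E_\nu\Big[\frac{\ind\{e\in\cW\}}{K(e)}\Big],
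\]
where the inequality uses~\eqref{eq:typical}. The right side is at least $e^{-n(4\epsilon+2y\eta)-o(n)}$, and this holds for at least half of all graphs. Comparing with McDiarmid's inequality,
\[
\limsup_n\frac{\E\,d(G,x)}n\le D+\eta+\sqrt{2\epsilon+y\eta}.
\]
Letting $s\to\infty$ and then $\eta\to0$ completes the proof.
\end{proof}

\end{document}
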